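# One trajectory determines a polygon, and the bounce spectrum determines a polyhedron

Claude

*Autonomous unpublished manuscript*

**Abstract.** Duchin, Erlandsson, Leininger and Sadanand proved that the set of all bounce sequences determines a simply connected polygon, up to similarity or the stretching of a right-angled table. We prove that for every polygon, rational or not and possibly with holes, the bounce sequence of almost every *single* trajectory already does so. We also prove bounce rigidity for polyhedra of every dimension, assuming only that a set of trajectories of positive measure is shared.

## 1. Introduction

### Definitions

A *table* is a compact connected polyhedral $d$-manifold with boundary $P\subset\mathbb R^d$, $d\ge2$. It need not be convex or simply connected. Its boundary is divided into finitely many flat polyhedral faces $F_i$, each the closure of its connected relative interior. Distinct faces meet only in the union $\Sigma$ of the relative boundaries. A *polygon* is a table with $d=2$. Faces carry distinct labels $i$. No compatibility between the labelings of different tables is assumed.

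Let $H_i$ be the hyperplane of $F_i$, $\nu_i$ its outward unit normal, and $R_ix=r_ix+b_i$ the reflection in $H_i$. Let $G_0\subset O(d)$ be the group generated by the $r_i$, and $G$ its closure. Primes denote the same objects for a second table $Q\subset\mathbb R^d$. A polygon is *rational* if $G$ is finite; otherwise $G=O(2)$.

A trajectory is *nonsingular* if it avoids $\Sigma$, as almost all do. A nonsingular $z=(x,v)\in P\times S^{d-1}$ has a bounce sequence $a(z)=(a_n)_{n\in\mathbb Z}$, where $a_1$ labels the next face hit. These sequences form the bounce spectrum $\mathsf B(P)$. Their finite blocks are the *words of $P$*. Each word is realized by an open set of initial conditions.

We call $P$ and $Q$ *equivalent* if an affine bijection $x\mapsto Ax+b$ takes $P$ to $Q$ and each $F_i$ to $F_i'$, with $Ar_i=r_i'A$ for all $i$. Such a map preserves trajectories, so $\mathsf B(P)=\mathsf B(Q)$. Since $A^{\mathsf T}A$ commutes with every $r_i$, the map is a similarity unless the normals split into two nonempty mutually orthogonal families. In the plane this exception consists of the right-angled tables.

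### Previous results

- Duchin, Erlandsson, Leininger and Sadanand [DELS] proved that simply connected, cyclically labeled polygons with $\mathsf B(P)=\mathsf B(Q)$ are equivalent. Their proof uses essentially the entire spectrum.
- Calderon, Coles, Davis, Lanier and Oliveira [C+] recovered adjacency and angles from $\mathsf B(P)$, which removes the assumption on labelings. Their method allows holes but does not locate them. They also showed that finitely many words cannot determine a polygon.
- Bobok and Troubetzkoy [BT] proved a one-trajectory theorem for simply connected, cyclically labeled polygons when $P$ is *rational*. The direction must be non-exceptional and uniquely ergodic, and the matching trajectory of $Q$ is assumed dense in $\partial Q$.

I know of no earlier theorem recovering an irrational polygon from one bounce sequence, and of no bounce rigidity theorem for $d\ge3$.

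### New results

Say that a nonsingular forward trajectory *determines* $P$ if every table $Q$ in which all its finite words occur is equivalent to $P$. In particular, no inequivalent table has a trajectory with the same bounce sequence.

**Theorem A.** *Let $P$ be any polygon, or any table in $\mathbb R^d$ with $G=O(d)$. Then almost every trajectory determines $P$. More precisely:*

1. *If $G=O(d)$, every forward trajectory that is dense in $P\times S^{d-1}$ determines $P$.*
2. *If $P$ is a rational polygon, every nonsingular forward trajectory in a non-exceptional, uniquely ergodic direction determines $P$.*

**Theorem B.** *Let $P,Q\subset\mathbb R^d$ be arbitrary tables, $d\geq 2$. Let $K$ be the set of nonsingular $z\in P\times S^{d-1}$ such that every finite block of $a(z)$ is a word of $Q$. If $K$ has positive measure, then $P$ and $Q$ are equivalent. In particular,*
$$\mathsf B(P)\subset\mathsf B(Q)\iff \mathsf B(P)=\mathsf B(Q)\iff P\text{ and }Q\text{ are equivalent.}$$

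The null set in Theorem A does not depend on $Q$. It cannot be removed, since all acute triangles share the sequence of the Fagnano orbit. Part 2 is a modest strengthening of [BT]; the main novelties are part 1 and Theorem B.

If the normals do not split as above, then $G$ is either finite or $O(d)$ [EP]. So Theorem A covers every indecomposable irrational polyhedron, for example the regular tetrahedron. For $d\ge3$ and $G\ne O(d)$ we prove Theorem B but not the one-trajectory statement.

The analytic tool, Theorem 3, extends the key step in OpenAI's proof that irrational triangles are ergodic [O]. Our proof follows their two-limit scheme, which builds on the Fourier calculus of Forni and Moll [FM]. What we add is that the scheme works on the frame bundle in any dimension, and with a unitary twist. We twist first by the linear parts of the reflections of $Q$ to recover directions, and then by their translation parts to recover positions. In the plane the second step needs a separate argument.

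### Results used without proof

A direction $v$ in a polygon is *non-exceptional* if no vector of $\pm G_0v$ is the direction of a side or of a trajectory joining two vertices. All but countably many directions are non-exceptional.

**(K)** In a rational polygon, the directional flow on the unfolded translation surface is minimal for non-exceptional $v$ [ZK], and uniquely ergodic for almost every $v$ [KMS].

**(U)** In a polygon, a non-periodic one-sided sequence codes at most one forward trajectory starting on the boundary ([GKT]; [Li] when there are holes). A trajectory with a periodic sequence is periodic, so its direction is exceptional. Hence a forward trajectory in a non-exceptional direction is the only one with its sequence.

**(GH)** Let $S$ be a minimal homeomorphism of a compact metric space. If a continuous real function has bounded Birkhoff sums along one orbit, it equals $\varphi\circ S-\varphi$ for a continuous $\varphi$ [GH].

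Throughout, $c,C>0$ are constants that may change from line to line.

## 2. Shadows

Fix finitely many hyperplanes. A *mirror path* is a piecewise linear path of constant speed whose velocity, at each corner, changes by reflection in one of the hyperplanes through that corner. It may also cross hyperplanes without reflecting. The following is a variant of Sinai's bound for polyhedral angles [S].

**Lemma 1.** *(a) If the hyperplanes have a common point, the number of corners of a mirror path is uniformly bounded. (b) In general, a mirror path with $n$ corners in a fixed compact set has length at least $cn-C$.*

*Proof.* (a) Let $0$ be the common point and induct on $d$. For $d=1$ there is at most one corner. In general the path unfolds, by linear isometries, into a line. If that line contains $0$, there is at most one corner. Otherwise the radial projection of the path to the unit sphere has length at most $\pi$.

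Cover the sphere by finitely many open sets $U_p\ni p$, each meeting only hyperplanes that contain $p$. By the Lebesgue number lemma, the path splits into boundedly many pieces, each projecting into one $U_p$. The orthogonal projection of such a piece to $p^\perp$ is a mirror path with the same number of corners, so induction applies.

(b) Cover the compact set by finitely many balls, each meeting only hyperplanes through its center, and apply (a). ∎

Call a sequence $a=(a_n)_{n\in\mathbb Z}$ *admissible* if all its finite blocks are words of $Q$. A *shadow* of $a$ is a sequence $(y_n,\omega_n)\in F'_{a_n}\times S^{d-1}$ such that
$$\omega_n=r'_{a_n}\omega_{n-1},\qquad y_{n+1}-y_n\in\mathbb R_{\ge0}\,\omega_n,\qquad [y_n,y_{n+1}]\subset Q,$$
and such that any $n$ consecutive segments have total length at least $cn-C$. The constants are those given by Lemma 1 for trajectories of $Q$.

These conditions are closed. So the pairs (admissible sequence, shadow) form a compact space. Every admissible sequence has a shadow, obtained as a limit of trajectories realizing longer and longer blocks.

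Define the unfolding maps by $W_0=\mathrm{id}$ and $W_n=W_{n-1}R'_{a_n}$ for $n\in\mathbb Z$. For any shadow,
$$W_n(y_n)=y_0+t_n\omega_0,\qquad\text{so}\qquad W_n(0)=t_n\omega_0+O(1),\tag{1}$$
where $t_n\ge cn-C$ and $-t_{-n}\ge cn-C$ for $n\ge0$. Hence $\omega(a):=\omega_0$ does not depend on the shadow, and
$$|\omega(a)-\omega(\tilde a)|\le C/n\quad\text{if $a,\tilde a$ agree on $[1,n]$ or on $[1-n,0]$.}\tag{2}$$

Project the points $W_n(0)$, $n\in\mathbb Z$, orthogonally to $\omega(a)^\perp$. Let $m(a)$ be the center of the smallest closed ball containing the projections, and put $\ell(a)=m(a)+\mathbb R\,\omega(a)$. Shifting $a$ replaces $W_n$ by $R'_{a_1}W_{n+1}$. This gives:

**Lemma 2.** *The function $m$ is Borel and bounded, and $\ell(\mathrm{shift}\,a)=R'_{a_1}\ell(a)$.*

For $z\in K$ we write $\omega(z),m(z),\ell(z)$ for the values at $a(z)$.

## 3. Twisted invariant functions

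View $e\in O(d)$ as a frame $(e_1,\dots,e_d)$. Let $e^\theta$ be the frame obtained by rotating $(e_1,e_2)$ through the angle $\theta$ in their plane. The *frame flow* on $P\times O(d)$ moves $x$ with velocity $e_1$, and replaces $e$ by $r_ie$ at a bounce on $F_i$. It preserves Lebesgue measure times Haar measure.

Let $\mathcal H$ be a separable complex Hilbert space. A *twist* is a family of continuous maps $\rho_i:O(d)\to U(\mathcal H)$ with
$$\rho_i(r_ie)\rho_i(e)=I,\qquad \rho_i(e^\theta)=\rho_i(e).$$
A function $f:P\times O(d)\to\mathcal H$ is *$\rho$-invariant* if, along almost every orbit, it is constant between bounces and satisfies $f(x,r_ie)=\rho_i(e)f(x,e)$ at bounces on $F_i$. Let $X$ and $Y$ denote differentiation in $x$ in the directions $e_1$ and $e_2$.

**Theorem 3.** *Every bounded measurable $\rho$-invariant function satisfies $Yf=0$ in the sense of distributions.*

*Proof.* **Setup.** If two convex polytopes $E,E'$ meet, then $\operatorname{dist}(x,E\cap E')\le C(\operatorname{dist}(x,E)+\operatorname{dist}(x,E'))$. So we can fix $c_0<1/10$ such that, with $q(x)=c_0\operatorname{dist}(x,\Sigma)$, the ball $B(x,10q(x))$ meets at most one face for each $x\in P$. Since $\Sigma$ has codimension two,
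$$\operatorname{vol}\{q\le\varepsilon\}\le C\varepsilon^2.\tag{3}$$

In such a ball, extend functions across $F_i$ by $u(R_ix,r_ie)=\rho_i(e)u(x,e)$. Derivatives and smoothness always refer to these extensions. The operators $X,Y$ respect the extension rule, and $\rho$-invariance gives $Xf=0$. Write $\nabla u=(Xu,Yu)$.

Let $S_\varepsilon u$ be the convolution in $x$ with a smooth radial probability kernel of radius $\varepsilon$ on $\{q>\varepsilon\}$, and zero elsewhere. On $\{q>\varepsilon\}$ it commutes with $X$ and $Y$. On that set, $S_\varepsilon$ and $\varepsilon YS_\varepsilon$ are uniformly bounded in $L^2$ and $L^\infty$, and $\|S_\varepsilon u\|_\infty\le\|u\|_\infty$. Smooth functions supported in the interior are dense in $L^2$, so for every $u\in L^2$,
$$\|S_\varepsilon u-u\|_2\to0,\qquad \varepsilon\|YS_\varepsilon u\|_{L^2(q>\varepsilon)}\to0.\tag{4}$$

Decompose $u=\sum_{k\in\mathbb Z}u_k$, where $u_k(x,e^\theta)=e^{\mathrm ik\theta}u_k(x,e)$. Since $\rho_i(e^\theta)=\rho_i(e)$, this decomposition commutes with extension and with $S_\varepsilon$.

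**An energy inequality.** Let $u$ vanish near $\Sigma$. Let $u$ and $w$ be smooth in $x$, with bounded derivatives, near the support of $u$. We claim that for every $k$,
$$|\langle\nabla u_k,\nabla w_k\rangle|\le2\int_P\big(|Xu|_x|Yw|_x+|Yu|_x|Xw|_x\big)\,dx,\tag{5}$$
where $|\cdot|_x$ is the $L^2$ norm on $\{x\}\times O(d)$.

Integration by parts for $X$ or $Y$ has no boundary term, because the contributions of $(x,e)$ and $(x,r_ie)$ cancel for $x\in F_i$. As $XY=YX$, we get $\langle Xu_k,Yw_k\rangle=\langle Yu_k,Xw_k\rangle$. With $D_\pm=X\mp\mathrm iY$, it follows that
$$E_k:=\langle\nabla u_k,\nabla w_k\rangle=\langle D_+u_k,D_+w_k\rangle=\langle D_-u_k,D_-w_k\rangle.$$
The operator $D_\pm$ shifts the Fourier index by $\pm1$. Therefore
$$\begin{aligned}E_{k-1}-E_{k+1}&=\langle(D_+u)_k,(D_+w)_k\rangle-\langle(D_-u)_k,(D_-w)_k\rangle\\&=2\mathrm i\big(\langle(Xu)_k,(Yw)_k\rangle-\langle(Yu)_k,(Xw)_k\rangle\big).\end{aligned}$$
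Also $E_k\to0$ as $k\to\infty$. Telescoping and applying Cauchy–Schwarz in each fiber proves (5).

**Step 1.** *If $|h|\le1$ and $Xh=0$, then $\|\nabla h_k\|_2\le C$, with $C$ independent of $h$ and $k$.*

Take a $(1/\varepsilon)$-Lipschitz cutoff $\psi:P\to[0,1]$ equal to $0$ on $\{q\le3\varepsilon\}$ and to $1$ on $\{q\ge4\varepsilon\}$. Put $u=S_\varepsilon(\psi h)$. Then $|Xu|,|Yu|\le C/\varepsilon$, and $Xu$ is supported in $\{q\le5\varepsilon\}$. By (3) and (5), $\|\nabla u_k\|_2\le C$. Since $u\to h$ in $L^2$, the bound passes to $h_k$.

**Step 2.** Assume $|f|\le1$, and fix $k$ and $\delta>0$. Let $\tau_\varepsilon(x,e)\in[0,\infty]$ be the least $|t|$ at which the orbit of $(x,e)$ lies in $\{q\le3\varepsilon\}$. Put
$$\chi=\min(1,\varepsilon\tau_\varepsilon/\delta),\qquad u^\varepsilon=S_\varepsilon(\chi f).$$
If $\chi\ne1$, the orbit lies in $\{q\le4\varepsilon\}$ at one of the times $j\varepsilon$ with $j\in\mathbb Z$, $|j|\le\delta/\varepsilon^2$. By (3), the set $\{\chi\ne1\}$ has measure at most $C(\delta+\varepsilon^2)$.

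The function $u^\varepsilon$ vanishes on $\{q\le2\varepsilon\}$. Since $\chi$ is $(\varepsilon/\delta)$-Lipschitz along orbits,
$$|u^\varepsilon|\le1,\qquad|Xu^\varepsilon|\le\varepsilon/\delta,\qquad|Yu^\varepsilon|\le C/\varepsilon.$$
Taking $u=w=u^\varepsilon$ in (5) gives $\|\nabla u_k^\varepsilon\|_2^2\le C/\delta$. Now take $w=S_\varepsilon f$, so that $Xw=0$ on the support of $u^\varepsilon$. Then (4) and (5) give
$$|\langle\nabla u^\varepsilon_k,S_\varepsilon\nabla f_k\rangle|\le\frac{C\varepsilon}{\delta}\|YS_\varepsilon f\|_{L^2(q>\varepsilon)}\longrightarrow0\qquad(\varepsilon\to0).$$

Along a subsequence, $u^\varepsilon$ converges weakly to some $f^\delta$, and $\nabla u_k^\varepsilon$ converges weakly to $\nabla f_k^\delta$. By Step 1 and (4), $S_\varepsilon\nabla f_k\to\nabla f_k$ strongly. Thus
$$|f^\delta|\le1,\qquad Xf^\delta=0,\qquad\|f^\delta-f\|_2^2\le C\delta,\qquad\langle\nabla f^\delta_k,\nabla f_k\rangle=0.$$
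Step 1 bounds $\|\nabla f_k^\delta\|_2$ independently of $\delta$. So $\nabla f^\delta_k\to\nabla f_k$ weakly as $\delta\to0$, and $\nabla f_k=0$. Summing over $k$ gives $Yf=0$. ∎

Suppose the $\rho_i$ are constant and $f$ depends only on $(x,e_1)$. As $e_2$ ranges over the unit vectors of $e_1^\perp$ and $\operatorname{int}P$ is connected, we conclude:
$$f\text{ is almost everywhere independent of }x.\tag{6}$$

Given linear reflections $r_i'$ indexed by the labels of $P$, let $\Gamma\subset O(d)\times O(d)$ be the closed group generated by the pairs $s_i=(r_i,r_i')$. Write its elements as $\gamma=(g,g')$. For $v\in S^{d-1}$, the *$v$-flow* on $P\times\Gamma$ moves $x$ with velocity $gv$, and replaces $\gamma$ by $s_i\gamma$ at a bounce on $F_i$.

**Corollary 4.** *The $v$-flow is ergodic for almost every $v$. In particular, if $G=O(d)$, the billiard flow of $P$ is ergodic.*

*Proof.* Let $F(x,\gamma,v)$ be a bounded measurable function invariant under these flows. Define $f(x,u)\in L^2(\Gamma)$ by $f(x,u)(\gamma)=F(x,\gamma,g^{-1}u)$. Then $f$ is $\rho$-invariant, with $\rho_i$ left translation by $s_i$. By (6), $F$ is independent of $x$. It is then invariant under left translation by each $s_i$, hence by $\Gamma$. So $F$ depends only on $v$, which proves the first statement.

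For the second, take $r_i'=r_i$ and use the factor map $(x,g)\mapsto(x,gv)$. ∎

Let $(x,v)$ be nonsingular, with bounce points $x_n\in F_{a_n}$. Put $\gamma_n=(g_n,g_n')=s_{a_n}\cdots s_{a_1}$. Call $(x,v)$ *typical* if $v$ is parallel to no face and the pairs $(x_n,\gamma_{n-1})$, $n\ge1$, equidistribute in $\bigsqcup_iF_i\times\Gamma$ for the normalization of
$$\max(\langle gv,\nu_i\rangle,0)\,dx\,d\gamma.\tag{7}$$
This is the invariant measure of the collision map of the $v$-flow. Right translation by $\gamma^{-1}$ conjugates the $v$-flow to the $gv$-flow and takes $(x,\gamma)$ to $(x,1)$. So Corollary 4 and Birkhoff's theorem show that almost every $(x,v)$ is typical.

A typical trajectory hits every face infinitely often. Taking $r_i'=r_i$, we see that if $K$ has positive measure, every label of $P$ is a label of $Q$. From now on $r_i'$ is the reflection belonging to $Q$. Labels of $Q$ not used by $P$ play no role in $\Gamma$.

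## 4. Recovering directions and positions

**Proposition 5.** *Suppose $K$ contains a typical point. Then there is an invertible linear map $A$ with $Ar_i=r_i'A$ for all labels $i$ of $P$, and $\omega(x,v)=Av/|Av|$ for every typical $(x,v)\in K$.*

*Proof.* Define
$$Av=\frac12\sum_i|F_i|\int_\Gamma\langle gv,\nu_i\rangle\,(g')^{-1}b_i'\,d\gamma.$$
The substitution $\gamma\mapsto\gamma s_j$ shows that $Ar_j=r_j'A$.

Let $(x,v)\in K$ be typical. We have $W_n(0)=\sum_{j=1}^n(g'_{j-1})^{-1}b'_{a_j}$. So $W_n(0)/n$ converges to a positive multiple of the integral of $(g')^{-1}b_i'$ against (7). The substitution $\gamma\mapsto s_i\gamma$ changes the signs of both $\langle gv,\nu_i\rangle$ and $(g')^{-1}b_i'$, so this integral equals $Av$. By (1), $Av$ is a positive multiple of $\omega(x,v)$.

Suppose $\ker A\ne0$. This subspace is invariant under each $r_i$, so each $\nu_i$ lies in it or is orthogonal to it. The normals span $\mathbb R^d$, so $J=\{i:A\nu_i=0\}$ is nonempty. Put $V=\operatorname{im}A$. The relation $Ar_i=r_i'A$ gives $\nu_i'\in V$ for $i\notin J$, and $\nu_i'\perp V$ for $i\in J$.

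A shadow of $a(x,v)$ has all $\omega_n\in V$, so it stays in $y_0+V$. It meets every $F_i'$ with $i\in J$, so all these hyperplanes $H_i'$ contain $y_0+V$.

Now take a trajectory segment in $Q$ realizing a block of $a(x,v)$, and project it to $V^\perp$. The result is a mirror path for hyperplanes with a common point, with one corner for each letter in $J$. Blocks of $a(x,v)$ contain arbitrarily many such letters. This contradicts Lemma 1(a). ∎

Replacing $Q$ by $A^{-1}Q$ preserves the trajectory segments that use only labels of $P$, so it does not change $K$. It suffices to prove that the new table is equivalent to $P$. After this replacement we say $Q$ is *normalized*: $r_i'=r_i$, and $\omega(x,v)=v$ at typical points of $K$.

**Proposition 6.** *Let $Q$ be normalized. Let $(x_0,v)\in K$ be typical, with no vector of $G_0v$ parallel to a face of $P$. Suppose there are $\lambda_g\in\mathbb R$ and $\beta_g\in\mathbb R^d$ such that the lines*
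$$L(x,g)=\lambda_gx+\beta_g+\mathbb R\,gv\qquad(x\in P,\ g\in G_0)$$
*all meet a fixed ball and satisfy $L(x,r_ig)=R_i'L(x,g)$ for $x\in F_i$. Then $P$ and $Q$ are equivalent.*

*Proof.* **The hyperplanes agree.** For $x\in F_i$ we have $r_ix=x-b_i$. So the hypothesis reads
$$\lambda_{r_ig}x+\beta_{r_ig}\equiv\lambda_gx+r_i\beta_g+b_i'-\lambda_gb_i\pmod{\mathbb R\,r_igv}.$$
Varying $x\in F_i$ shows that $\lambda_g=\lambda$ is constant.

The isometries $y\mapsto r_iy+b_i'-\lambda b_i$ therefore permute the lines $L_g=\beta_g+\mathbb R\,gv$, which all pass within bounded distance of $0$. So the orbit of $0$ under the group they generate stays within bounded distance of each $L_g$. Some $r_iv$ differs from $\pm v$, so two of these lines are not parallel. The orbit is thus bounded, and its circumcenter $b$ is fixed by the group.

This says that $\Phi(x)=\lambda x+b$ satisfies $R_i'\Phi=\Phi R_i$. If $\lambda=0$, all $R_i'$ would fix $b$, contrary to (1). Replacing $Q$ by $\Phi^{-1}Q$, we may assume $H_i'=H_i$ for all labels of $P$.

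**The trajectories agree.** Now $W_n$ also unfolds the trajectory of $(x_0,v)$ in $P$. So a shadow of its sequence unfolds onto a line $x_0+\eta+\mathbb Rv$ with $\eta\perp v$, traversed in the direction $v$. The $n$-th segment of the shadow lies on the line of the $n$-th flight in $P$, translated by $g_n\eta$.

By a *chord* we mean a segment in the direction $v$ with interior in $\operatorname{int}P$ and endpoints in $\partial P\setminus\Sigma$. By typicality, every chord is a limit of flights along which $g_n\to I$.

Suppose $\eta\ne0$. Choose a 2-plane $\Pi$ parallel to $v$ and $\eta$ that meets $\operatorname{int}P$ and meets $\Sigma$ in a finite set. Parametrize its lines of direction $v$ by $t=\langle\cdot,\eta\rangle$, and let $t^*$ be the supremum of $t$ on $\Pi\cap\operatorname{int}P$. Choose chords in $\Pi$ at levels $t^{(k)}\uparrow t^*$, all running from one face $F_i$ to one face $F_j$.

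The signed distance $\tau(t)$ from $H_i$ to $H_j$ along the line at level $t$ is affine in $t$, and $\tau(t^{(k)})>0$. If $\tau(t^*)>0$, the chords would converge to a segment of $\partial P$ parallel to $v$, which is impossible. So $\tau(t^*)=0$, and $\tau(t^{(k)}+|\eta|^2)<0$ for large $k$.

Thus the line of some chord, translated by $\eta$, meets $H_j$ strictly before $H_i$. For a nearby flight with $g_n$ near $I$, the shadow would have to move backwards. This contradiction gives $\eta=0$.

So the shadow is the trajectory itself. By density, $F_i\subset F_i'$ and $P\subset Q$. Then $\operatorname{int}P$ is open and closed in $\operatorname{int}Q$. Hence $P=Q$ and $F_i=F_i'$. ∎

## 5. Proof of Theorem B for $d\ge3$

Normalize $Q$. Applying (6) to $1_K$ shows that $K=P\times\mathcal D$ up to a null set, where $\mathcal D\subset S^{d-1}$ is $G_0$-invariant and has positive measure.

Almost everywhere on $K$ we have $\ell(x,v)=m(x,v)+\mathbb Rv$ with $m(x,v)\perp v$. By Lemma 2, at a bounce on $F_i$,
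$$\langle m(x,r_ie_1),r_ie_3\rangle=\langle m(x,e_1),e_3\rangle-\langle b_i',e_3\rangle.$$
So for each $s\in\mathbb R$ the function
$$f^s(x,e)=1_K(x,e_1)\exp\big(\mathrm is\langle m(x,e_1),e_3\rangle\big)$$
is $\rho$-invariant for $\rho_i(e)=\exp(-\mathrm is\langle b_i',e_3\rangle)$. This is a twist because rotating $(e_1,e_2)$ does not move $e_3$.

Theorem 3 gives $Yf^s=0$. Since $m$ is bounded, we may differentiate in $s$ at $0$. For almost every $v\in\mathcal D$, the distribution $m=m(\cdot,v)$ on $\operatorname{int}P$ therefore satisfies
$$\partial_vm=0,\qquad\langle\partial_wm,\xi\rangle=0\quad\text{for all orthonormal }w,\xi\in v^\perp.$$

A linear map for which every vector is an eigenvector is scalar. So in orthonormal coordinates on $v^\perp$ we have $\partial_jm_k=\lambda\delta_{jk}$ for a distribution $\lambda$. Since $\dim v^\perp\ge2$, for each $j$ we can choose $k\ne j$. Then
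$$\partial_j\lambda=\partial_j\partial_km_k=\partial_k\partial_jm_k=0.$$
Also $\partial_v\lambda=0$. So $\lambda$ is constant, and
$$\ell(x,v)=\lambda(v)x+\beta(v)+\mathbb Rv\quad\text{for almost every }x.$$

As $G_0$ is countable, we can choose a typical $(x_0,v)\in K$ such that this holds for every direction in $G_0v$, and none of these directions is parallel to a face. Lemma 2 gives the remaining hypotheses of Proposition 6 for almost every $x$, hence for every $x$ by continuity. So $P$ and $Q$ are equivalent. ∎

## 6. Polygons

### 6.1 Continuity and monotonicity

Let $v$ be non-exceptional for $P$, and let $v^\perp$ now denote its rotation by $\pi/2$. Let $\mathcal X_v$ be the closure of the set of sequences $a(x,v)$. The *future* of $a$ is $(a_n)_{n\ge1}$ and its *past* is $(a_n)_{n\le0}$.

**Lemma 7.** *Let $\varphi$ be continuous on $\mathcal X_v$ and take equal values at any two sequences with the same future or the same past. Then $x\mapsto\varphi(a(x,v))$ extends continuously to $P$. Near each interior point, the extension is obtained from its restriction to some side by projection along $v$.*

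*Proof.* The line $p+\mathbb Rv$ cuts a small neighborhood of $p$ in $P$ into at most three sectors. Any fixed finite block of $a(x,v)$ changes only across finitely many segments parallel to $v$. So $a(x,v)$ converges as $x\to p$ within one sector.

The trajectory separating two adjacent sectors avoids vertices in the future or in the past, because $v$ is non-exceptional. So the two limits have the same future or the same past, and $\varphi$ agrees on them.

For the same reason, one of the two rays from an interior point in the directions $\pm v$ first meets $\partial P$ in the interior of a side. This gives the last assertion. ∎

Consecutive letters of an admissible sequence are distinct. Hence, as long as a shadow avoids the vertices of $Q$, it is a genuine billiard trajectory or runs along a side.

**Lemma 8.** *Suppose $r_i'=r_i$ for all labels of $P$. Let $h:P\to\mathbb R$ be continuous. Suppose that for every nonsingular $(x,v)$, the sequence $a(x,v)$ has a shadow with $\omega_0=v$ and $\langle y_0,v^\perp\rangle=h(x)$. Then $h$ is monotone on each side.*

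*Proof.* Reversing time if necessary, assume $v$ points into $P$ along $F_i$. For $x\in F_i$, the value $h(x)$ determines $y_0\in F_i'$. Discard the countably many values that come from a singular point $(x,v)$ of $P$ or a singular point $(y_0,v)$ of $Q$.

For any remaining value, the shadow is the trajectory of $(y_0,v)$. This determines $a(x,v)$, and hence $x$ by (U). A continuous function on an interval that takes all but countably many of its values at most once is monotone. ∎

### 6.2 Proof of Theorem B for irrational polygons

By Corollary 4, $K$ has full measure. So every word of $P$ is a word of $Q$. Normalize $Q$; it is then irrational too. By (2) and the density of typical points, $\omega(x,v)=v$ for all nonsingular $(x,v)$.

**The functions $h_v$.** Let $v$ be non-exceptional for both tables. A shadow of $a\in\mathcal X_v$ has $\omega_0=v$, so it visits a vertex of $Q$ at most once. If two such shadows have the same future, their tails are genuine trajectories, and these coincide by (U). So the shadows unfold onto the same line. The same holds for the past.

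Thus $\varphi(a)=\langle y_0,v^\perp\rangle$ is well defined on $\mathcal X_v$. It is continuous, by compactness of the space of shadows. Lemmas 7 and 8 give a continuous function $h_v:P\to\mathbb R$ that is monotone on each side.

The monotonicity is strict. A shadow with given $(y_0,v)$ is determined by the finite string of labels it uses during its one visit to a vertex. So only countably many sequences have such a shadow. By (U), an interval in a side of $P$ carries uncountably many sequences.

Hence $h_v$ is, locally in $\operatorname{int}P$, a strictly monotone function of $\langle x,v^\perp\rangle$. By connectedness it is either increasing everywhere or decreasing everywhere. Record this by a sign $\sigma(v)$. On $F_i$, replacing $v$ by $r_iv$ changes each of $h_v(x)$ and $\langle x,v^\perp\rangle$ to its negative plus a constant. So $\sigma(r_iv)=\sigma(v)$.

**Sides map onto sides.** Let $Z$ be the set of nonsingular points $(y,v)$ of $Q$ whose bounce sequence equals $a(x,v)$ for some nonsingular point $(x,v)$ of $P$. It is invariant, and it is Lebesgue measurable as a projection of a Borel set. Strict monotonicity and Fubini's theorem show that it has positive measure. By Corollary 4 applied to $Q$, it has full measure.

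So $Q$ has no additional sides, and for almost every $v$,
$$h_v(F_i)=\{\langle y,v^\perp\rangle:y\in F_i'\}\quad\text{for all }i.$$
Fix a $G_0$-orbit $\mathcal O$ consisting of such directions. It is dense in the circle, and $\sigma$ is constant on it.

**Vertices.** Let $p$ be an endpoint of $F_i$. Let $p'$ be its image under the map $x\mapsto\lambda x+b$ that takes $F_i$ onto the parallel segment $F_i'$ and has $\operatorname{sign}\lambda=\sigma$. Then $h_v(p)=\langle p',v^\perp\rangle$ for all $v\in\mathcal O$. In particular $p'$ depends only on $p$, not on $i$.

If $[p,q]$ is a side or an interior diagonal of $P$, monotonicity along it gives
$$\operatorname{sign}\langle q'-p',v^\perp\rangle=\sigma\operatorname{sign}\langle q-p,v^\perp\rangle\qquad(v\in\mathcal O).$$
By density of $\mathcal O$, the vector $q'-p'$ is a positive multiple of $\sigma(q-p)$.

Triangulate $P$ by diagonals. On the vertices of each triangle, $p\mapsto p'$ has the form $\lambda p+b$ with $\lambda\ne0$. Triangles sharing an edge have the same $\lambda$ and $b$. So a single such map takes every $F_i$ to $F_i'$, and hence $P$ to $Q$. ∎

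### 6.3 Proof of Theorem A, part 2

Let $P$ be rational and let $v$ be non-exceptional and uniquely ergodic. Consider the flow with velocity $gv$ on $P\times G$. Let $I$ be the disjoint union of the sides $F_i\times\{g\}$ along which $gv$ points inward, with the coordinate $s=\langle x,g(v^\perp)\rangle$. The return map $T$ to $I$ is a minimal, uniquely ergodic interval exchange.

Suppose all words of one forward trajectory in the direction $v$ occur in $Q$. By minimality, every nonsingular point $(x,gv)$ lies in $K$, and every label of $P$ is a label of $Q$.

**Step 1: $\omega$ is constant on each $P\times\{g\}$.** As in [BT], we show that its derivative vanishes. By (2) and Lemma 7, $\omega$ extends continuously to $P\times G$.

Cut $I$ at the points that hit a vertex within $n$ steps. These lie on finitely many backward orbit segments of length $n$. By unique ergodicity, an interval $J\subset I$ contains at most $Cn|J|+o(n)$ of them. Between consecutive cuts, $\omega$ varies by at most $C/n$. Letting $n\to\infty$ shows that $\omega$ is Lipschitz on each component of $I$.

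Fix $\delta>0$. Put $n=\lfloor\delta/\varepsilon\rfloor$ and $\Delta u(s)=u(s+\varepsilon)-u(s)$. Outside a set of measure at most $C\delta$, the points $s$ and $s+\varepsilon$ have the same first $n$ letters, and $T^n(s+\varepsilon)=T^ns+\varepsilon$.

By Lemma 2, the line $\ell(s)$ passes through $m(s)$ and $W_n(m(T^ns))$. By (1), the second point lies at least $cn-C$ further in the direction $\omega(s)$. The same holds for $s+\varepsilon$, with the same $W_n$. So for small $\varepsilon$, outside the exceptional set,
$$|\Delta\omega(s)|\le\frac Cn\big(|\Delta m(s)|+|\Delta m(T^ns)|\big).$$
Integrating, and using the Lipschitz bound on the exceptional set, gives
$$\varepsilon^{-1}\|\Delta\omega\|_1\le C\delta+C\delta^{-1}\|\Delta m\|_1.$$
Since $m$ is bounded and measurable, $\|\Delta m\|_1\to0$ as $\varepsilon\to0$. Hence $\|d\omega/ds\|_1\le C\delta$ for every $\delta>0$.

So $\omega$ is constant on each component of $I$, and by reflection on every $F_i\times\{g\}$. By Lemma 7 it takes a single value $\omega(g)$ on $P\times\{g\}$.

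**Step 2: normalization.** We have $\omega(r_ig)=r_i'\omega(g)$. If a product of the $s_i$ equals $(1,g')$, then $g'$ fixes $\omega(1)$ and has determinant $1$, so $g'=1$. Thus $\Gamma\cong G$. By unique ergodicity, all nonsingular points $(x,gv)$ are typical. Proposition 5 lets us normalize $Q$.

**Step 3: positions.** Let $\mathcal X$ be the closure of the set of pairs $(a(x,gv),g)$. The map $S(a,g)=(\mathrm{shift}\,a,r_{a_1}g)$ is a minimal homeomorphism of $\mathcal X$, because $T$ has bounded return times to every interval.

Take one point $(a,g_0)\in\mathcal X$ and a shadow of $a$, and define $g_n$ by $g_n=r_{a_n}g_{n-1}$. The numbers $h_n=\langle y_n,g_n(v^\perp)\rangle$ are bounded, and
$$h_{n+1}-h_n=\langle b'_{a_{n+1}},g_{n+1}(v^\perp)\rangle.\tag{8}$$
The right side is a continuous function evaluated at $S^n(a,g_0)$. By (GH), there is a continuous $\varphi$ on $\mathcal X$ with $\varphi(S^n(a,g_0))=h_n$. By minimality and compactness, every $(a,g)\in\mathcal X$ has a shadow with $\langle y_0,g(v^\perp)\rangle=\varphi(a,g)$, and $\varphi$ obeys (8) along every orbit.

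Suppose two points of $\mathcal X$ have the same $g$ and the same future. Along their forward orbits, the difference of the values of $\varphi$ is constant by (8). It tends to zero by uniform continuity, so it is zero. The same holds for the past.

By Lemmas 7 and 8, $\varphi$ induces a continuous function $h$ on $P\times G$ that is monotone on each side. By (8), $h\circ T-h$ is piecewise constant. So $dh$ is a finite, nonatomic, $T$-invariant signed measure on $I$. Unique ergodicity, applied to its positive and negative parts, gives $dh=\lambda\,ds$.

By reflection and Lemma 7, the function $h(x,g)-\lambda\langle x,g(v^\perp)\rangle$ is constant on each $P\times\{g\}$. The lines
$$L(x,g)=\{y:\langle y,g(v^\perp)\rangle=h(x,g)\}$$
therefore have the form required in Proposition 6, and (8) is the required reflection law. So $P$ and $Q$ are equivalent. ∎

## 7. Conclusion of the proofs

**Theorem B.** Section 5 covers $d\ge3$, and Section 6.2 covers irrational polygons. If $P$ is a rational polygon and $K$ has positive measure, then by (K) it contains a point whose direction is non-exceptional and uniquely ergodic. Section 6.3 then applies. ∎

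**Theorem A.** Part 2 was proved in Section 6.3, and by (K) it covers almost every trajectory of a rational polygon.

For part 1, a forward trajectory dense in $P\times S^{d-1}$ contains every word of $P$. If all its words occur in $Q$, then $K$ has full measure, and Theorem B applies. When $G=O(d)$, almost every forward trajectory is dense, by Corollary 4. ∎
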